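\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{ithm}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{chunk}[equation]{}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\calo}{\mathcal O}
\newcommand{\bsf}{\boldsymbol f}
\newcommand{\bsx}{\boldsymbol x}
\newcommand{\bsy}{\boldsymbol y}
\newcommand{\bsz}{\boldsymbol z}
\newcommand{\bsY}{\boldsymbol Y}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\spec}{\operatorname{Spec}}
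\newcommand{\tor}{\operatorname{Tor}}
\newcommand{\knot}[1]{\operatorname{K}_0^{\fm}(#1)}
\newcommand{\shift}{\mathsf\Sigma}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Virtual degree sequences]{Multiplicities and Betti numbers in local algebra\\ via virtual degree sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Betti numbers and the Dutta multiplicity of a short complex over a noetherian local ring of dimension $d$ are shown to be those of a pure resolution, for a unique sequence of real degrees. The main theorem says that the $j$th gap in this sequence is at least the $d$th root of the multiplicity of the ideal of entries of the $j$th differential. The bound is sharp and holds in every characteristic. It extends to all local rings the inequalities that Iyengar, Ma, and Walker proved for standard graded rings of positive characteristic, and it settles their conjecture on Dutta multiplicities. It also sharpens Lech's inequality for flat local maps with artinian closed fiber.
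\end{abstract}

\keywords{Betti number, Dutta multiplicity, Lech's conjecture, pure resolution, short complex}
\subjclass[2020]{13D40 (primary); 13D02, 13D15, 13D22, 13H15 (secondary)}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(R,\fm)$ be a commutative noetherian local ring of dimension $d\ge1$. A complex
\[
F=\quad 0\lra F_d\xrightarrow{\ \partial_d\ }\cdots\lra F_1\xrightarrow{\ \partial_1\ }F_0\lra0
\]
of finite free $R$-modules is \emph{short} if its homology is nonzero and of finite length. The question behind this paper is the following.
\begin{quote}
How does the multiplicity $e(R)$ constrain the Betti numbers $\beta_i(F)$ and the Dutta multiplicity $\chi_\infty(F)$ of a short complex?
\end{quote}

Iyengar, Ma, and Walker \cite[Theorem 3]{IMW} proved that
\begin{equation}\label{eq:imw}
\binom di\chi_\infty(F)\ge\beta_i(F)\,e(R)\qquad\text{for }0\le i\le d
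\end{equation}
when $R$ is the localization at the irrelevant ideal of a standard graded algebra over a field of positive characteristic. They conjectured that $\chi_\infty(F)\ge e(R)$ over every local ring, and showed that this would imply Lech's conjecture \cite[Conjecture 8.1, Proposition 8.3]{IMW}. They later treated certain two-dimensional rings \cite[Theorem 6.9]{IMW3}. Lech's conjecture has now been proved by OpenAI \cite{OA1}, and that paper also establishes $\chi_\infty(F)\ge e(R)$ for complete local domains of positive characteristic. Its main estimate bounds the zeroth homology from below in terms of $\beta_0(F)$. To our knowledge, the other inequalities in \eqref{eq:imw} have remained open for general local rings, as has the conjecture in characteristic zero and in mixed characteristic.

We prove all of these, as consequences of a stronger statement. A \emph{degree sequence} is a list $\sigma=(\sigma_0<\dots<\sigma_d)$ of real numbers. Set
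\[
\pi_i(\sigma)=\frac{d!}{\prod_{l\ne i}|\sigma_l-\sigma_i|}\,.
\]
If a graded module of finite length $\ell$ over a polynomial ring in $d$ variables has a pure resolution with shifts $\sigma$, then its Betti numbers are $\ell\,\pi_i(\sigma)$; see \cite{HK,HM}. A short complex over a local ring has no shifts. Nevertheless, numerically it behaves as if it were pure.

\begin{ithm}\label{th:A}
Let $R$ be any local ring of dimension $d\ge1$ and $F$ a minimal short complex over $R$. There is a unique degree sequence $\sigma$ with $\sigma_0=0$ and
\[
\beta_i(F)=\chi_\infty(F)\,\pi_i(\sigma)\qquad\text{for }0\le i\le d.
\]
The ideal $I_j$ generated by the entries of $\partial_j$ is $\fm$-primary, and
\[
\sigma_j-\sigma_{j-1}\ \ge\ e(I_j)^{1/d}\qquad\text{for }1\le j\le d.
\]
\end{ithm}

We call $\sigma$ the \emph{virtual degree sequence} of $F$. Its gaps are at least $e(R)^{1/d}$. This answers the opening question as precisely as possible: as $R$ and $F$ vary, the sequences $\sigma/e(R)^{1/d}$ are dense among those that start at $0$ and have all gaps at least $1$; see Proposition~\ref{pr:sharp}. Multiplying the bounds on the gaps gives the next result.

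\begin{ithm}\label{th:B}
The inequalities \eqref{eq:imw} hold for every short complex $F$ over every local ring. In particular $\chi_\infty(F)\ge e(R)$. If equality holds in \eqref{eq:imw} for one $i$, then it holds for all $i$.

Moreover, if $F$ is minimal, $I$ is $\fm$-primary, and $I_j\subseteq\overline{I^{s_j}}$ for each $j$, then
\[
\chi_\infty(F)\ \ge\ \beta_0(F)\,e(I)\,\frac{s_1(s_1+s_2)\cdots(s_1+\dots+s_d)}{d!}\,.
\]
\end{ithm}

The last inequality is a local form of the lower bound in the multiplicity conjecture of Herzog, Huneke, and Srinivasan, proved for graded modules in \cite{ES}.

Theorem~\ref{th:A} is much stronger than \eqref{eq:imw}, even for graded rings. For instance, when $d=2$ and the Betti numbers are $(a,a+b,b)$, it reads
\[
\chi_\infty(F)\ \ge\ \frac{a+b}2\,\max\Bigl\{\frac ab\,e(I_1),\ \frac ba\,e(I_2)\Bigr\}.
\]
For $a=1$ this bound is quadratic in $b$, while \eqref{eq:imw} is linear. As another illustration, take $F$ to be the minimal resolution of $R/J$, with $R$ regular and $J$ an $\fm$-primary ideal. Then $d!\,\ell(R/J)=\sigma_1\cdots\sigma_d\ge\sigma_1^d\ge e(J)$, so the theorem refines Lech's bound for multiplicity in terms of colength \cite{Le}.

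The theorem also improves the inequality $e(S)\ge e(R)$ for flat local maps.

\begin{ithm}\label{th:C}
Let $R\to S$ be a flat local map whose closed fiber $\overline S$ is artinian, of embedding dimension $h\ge1$. Present $\overline S$ as a quotient of a regular local ring $Q$ of dimension $h$, and let $\delta$ be the smallest gap in the virtual degree sequence of its minimal $Q$-free resolution. Then
\[
\frac{e(S)}{e(R)}\ \ge\ \frac{\ell(\overline S)}{\delta^h}\ \ge\ \frac{\beta^Q_i(\overline S)}{\binom hi}\qquad\text{for }0\le i\le h.
\]
In particular, $e(S)/e(R)$ is at least the type of $\overline S$, and if $e(S)=e(R)$ then $\overline S$ is a complete intersection.
\end{ithm}

Several ingredients of the proofs come from earlier work. The vector bundles in Section~\ref{se:blowup} are those of Eisenbud and Schreyer \cite{ES}, and our linear functionals are modeled on their truncated pairings; see also \cite{EE,IMW2}. The idea of using these bundles on the blowup of a parameter ideal is from \cite{OA1}. So is the use of roots of parameters, the Brian\c con--Skoda theorem, and normalized length in this problem. The idea of comparing Euler characteristics by Galois descent in rational $K$-theory with supports is from OpenAI's proof of Serre's positivity conjecture \cite{OA2}. We include proofs of what we need from these two preprints.

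The new points are the virtual degree sequence, an inequality that constrains only one differential at a time (Theorem~\ref{th:key}), and a Morse inequality for Dutta multiplicities (Theorem~\ref{th:morse}). The argument in \cite{OA1} produces a complex whose homology lies in one degree, up to modules of normalized length zero. Ours need not have this property, and the Morse inequality controls the remaining degrees.

Finally, \cite[Conjecture 1]{IMW} predicts that $\ell(M)\ge e(R)$ for every nonzero module $M$ of finite projective dimension. We obtain this for all complete intersections, in Corollary~\ref{co:ci}, but not for general Cohen--Macaulay rings, where length and Dutta multiplicity can differ.

\section{Dutta multiplicities and short complexes}

This section fixes notation and collects standard facts. Local rings are noetherian unless stated otherwise, and complexes are indexed homologically. Throughout, $(R,\fm,k)$ is local of dimension $d\ge1$. We write $K(\bsy)$ for the Koszul complex on a sequence $\bsy$, and $\knot R$ for the Grothendieck group of perfect complexes with finite length homology. The Euler characteristic of such a complex $Z$ is denoted $\chi(Z)$.

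\begin{chunk}\label{ch:dutta}
When $R$ is complete, the Dutta multiplicity $\chi_\infty(Z)$ is the value of the localized Chern character $\operatorname{ch}_d(Z)$ on the $d$-dimensional fundamental cycle of $\spec R$. In general one passes to the completion. This is the definition in \cite[\S8]{IMW}, and in positive characteristic it agrees with the usual Frobenius limit. For the following properties see \cite[Chapter 18]{Fu}, \cite{Ro98}, and \cite{KR}.
\begin{enumerate}
\item $\chi_\infty$ is a homomorphism $\knot R\to\bbQ$, and $\chi_\infty(K(\bsy))=e(\bsy)$ for each system of parameters $\bsy$. If $R$ is a complete intersection, then $\chi_\infty=\chi$.
\item If $R$ is complete, then $\chi_\infty(Z)=\sum_\fp\ell(R_\fp)\,\chi_\infty(Z/\fp Z)$, where $\fp$ ranges over the primes with $\dim R/\fp=d$.
\item If $R\subseteq S$ is a finite extension of complete local domains with the same residue field, then $\chi_\infty(Z\otimes_RS)=\rank_R(S)\,\chi_\infty(Z)$.
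\item Let $\psi^t$ be the Adams operations of Gillet and Soul\'e \cite{GS}. Then $\chi(\psi^tZ)$ is a polynomial in $t\ge1$ of degree at most $d$, and the coefficient of $t^d$ is $\chi_\infty(Z)$; see \cite[Theorem 3.1]{KR}.
\end{enumerate}
Hilbert--Samuel multiplicities obey the formulas in (2) and (3) as well. By (4), $\chi_\infty$ is invariant under automorphisms of $R$, and under flat local maps $R\to S$ for which $\fm S$ is the maximal ideal. Such a map can be chosen with $S$ complete and its residue field algebraically closed.
\end{chunk}

\begin{lemma}\label{le:ranks}
Let $F$ be a minimal short complex. There are positive integers $r_1,\dots,r_d$ such that $\beta_i(F)=r_i+r_{i+1}$ for all $i$, where $r_0=r_{d+1}=0$. Each ideal $I_j$ is $\fm$-primary.
\end{lemma}

\begin{proof}
For a prime $\fp\ne\fm$ the complex $F\otimes_Rk(\fp)$ is exact. Hence the rank $r_j$ of $\partial_j\otimes k(\fp)$ is independent of $\fp$, and $\beta_i=r_i+r_{i+1}$. Suppose $r_j=0$ for some $1\le j\le d$, and choose $\fp$ with $\dim R/\fp=d$. Then $\partial_j$ vanishes modulo $\fp$. So $F/\fp F$ is a direct sum of two complexes of length less than $d$ with finite length homology, and one of them is not exact. This contradicts the New Intersection Theorem \cite{Ro89}. Thus $r_j>0$, and so $I_j$ lies in no prime other than $\fm$.
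\end{proof}

\section{Virtual degree sequences}

In this section we state the inequality on which the paper rests and derive Theorems~\ref{th:A} and~\ref{th:B} from it.

\begin{chunk}
Fix a degree sequence $\sigma$ and an index $1\le j\le d$. Set
\[
\Phi(z)=-\frac1{(d-1)!}\int_0^z\prod_{l\ne j-1,j}(\sigma_l-u)\,du\,.
\]
For a vector $b=(b_0,\dots,b_d)$ with $\sum_i(-1)^ib_i=0$, set
\[
L_{\sigma,j}(b)=\frac1{(\sigma_j-\sigma_{j-1})^d}\sum_{i=0}^d(-1)^ib_i\,\Phi(\sigma_i)\,.
\]
This number does not change when $\sigma$ is translated or multiplied by a positive scalar.

For a polynomial $f$ of degree at most $d$, Lagrange interpolation shows that $\sum_i(-1)^i\pi_i(\sigma)f(\sigma_i)$ is $(-1)^dd!$ times the coefficient of $z^d$ in $f$. The leading term of $\Phi$ is $(-1)^dz^d/d!$, so
\begin{equation}\label{eq:Lpure}
L_{\sigma,j}(\pi(\sigma))=(\sigma_j-\sigma_{j-1})^{-d}.
\end{equation}
\end{chunk}

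\begin{theorem}\label{th:key}
Let $F$ be a complex of finite free $R$-modules in degrees $0,\dots,d$ with finite length homology, and set $b_i=\rank F_i$. Let $I$ be an $\fm$-primary ideal and $j$ an index such that $\partial_j(F_j)\subseteq IF_{j-1}$. Then every degree sequence $\sigma$ satisfies
\[
\chi_\infty(F)\ \ge\ e(I)\,L_{\sigma,j}(b)\,.
\]
\end{theorem}

The proof is completed in Section~\ref{se:proof}. To apply the theorem we choose $\sigma$ to match the Betti numbers. The argument below is the one commonly used for the Hobby--Rice theorem \cite{HR}.

\begin{lemma}\label{le:exist}
Let $r_1,\dots,r_d$ be positive real numbers and $b_i=r_i+r_{i+1}$, where $r_0=r_{d+1}=0$. Then $b=\mu\,\pi(\sigma)$ for some degree sequence $\sigma$ and some $\mu>0$.
\end{lemma}

\begin{proof}
For $z\in\bbR^d$ with $\sum|z_j|=1$, set $\sigma_i=|z_1|+\dots+|z_i|$. Let $f_z$ be the step function on $[0,1]$ with value $\operatorname{sgn}(z_j)r_j$ on $(\sigma_{j-1},\sigma_j)$. The map
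\[
z\longmapsto\Bigl(\int_0^1f_z(u)u^m\,du\Bigr)_{0\le m\le d-2}
\]
is continuous and odd, from a $(d-1)$-sphere to $\bbR^{d-1}$. By the Borsuk--Ulam theorem it vanishes at some $z$.

This $f_z$ changes sign at least $d-1$ times, since otherwise a polynomial of degree at most $d-2$ would have the same sign as $f_z$ almost everywhere. So the $z_j$ are nonzero and alternate in sign. For each polynomial $f$ of degree less than $d$ we get
\[
0=\pm\int_0^1f_zf'=\sum_{j=1}^d(-1)^jr_j\bigl(f(\sigma_j)-f(\sigma_{j-1})\bigr)=\sum_{i=0}^d(-1)^ib_if(\sigma_i)\,.
\]
By Vandermonde's determinant, the solutions $b$ of these equations form a line, and that line contains $\pi(\sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:A}]
By Lemmas~\ref{le:ranks} and~\ref{le:exist} we have $\beta(F)=\mu\,\pi(\sigma)$ with $\mu>0$ and $\sigma_0=0$. Theorem~\ref{th:key} and \eqref{eq:Lpure} give
\[
\chi_\infty(F)\ \ge\ \mu\,e(I_j)\,(\sigma_j-\sigma_{j-1})^{-d}\ >\ 0\,.
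\]
Since $\pi(g\sigma)=g^{-d}\pi(\sigma)$ for $g>0$, we may rescale $\sigma$ so that $\mu=\chi_\infty(F)$. The inequality then becomes the asserted bound on the $j$th gap.

It remains to prove uniqueness. For each integer degree sequence $\tau$ there is a graded module of finite length over $\bbQ[x_1,\dots,x_d]$ with a pure resolution of type $\tau$; see \cite{EFW,ES}. Localize this resolution and apply Theorem~\ref{th:key} with $I=(\bsx)^{\tau_j-\tau_{j-1}}$. This yields
\[
(\tau_j-\tau_{j-1})^d\,L_{\sigma,j}(\pi(\tau))\le1\,.
\]
The left side is continuous in $\tau$ and invariant under scaling $\tau$, so the inequality holds for all real degree sequences $\tau$. If $\pi(\tau)=\pi(\sigma)$, then by \eqref{eq:Lpure} it says $\tau_j-\tau_{j-1}\le\sigma_j-\sigma_{j-1}$. By symmetry, $\sigma$ and $\tau$ have the same gaps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}]
We may assume $F$ is minimal. Theorem~\ref{th:A} gives
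\[
d!\,\chi_\infty(F)=\beta_i(F)\prod_{l\ne i}|\sigma_l-\sigma_i|\ \ge\ \beta_i(F)\,i!\,(d-i)!\,e(R),
\]
because $e(I_j)\ge e(R)$. Equality holds exactly when every gap equals $e(R)^{1/d}$, and this condition does not involve $i$. If $I_j\subseteq\overline{I^{s_j}}$, then $e(I_j)\ge s_j^d\,e(I)$. Hence $\sigma_l\ge(s_1+\dots+s_l)\,e(I)^{1/d}$, and the case $i=0$ of the equality above gives the last assertion.
\end{proof}

The next result removes the hypothesis that the associated graded ring be a complete intersection from the corresponding theorem in \cite[\S3]{IMW}. It follows from Theorem~\ref{th:B} and \ref{ch:dutta}(1).

\begin{corollary}\label{co:ci}
If $R$ is a complete intersection and $M$ is a module of finite length and finite projective dimension, then $\binom di\ell(M)\ge\beta_i(M)\,e(R)$ for all $i$.\qed
\end{corollary}

We end the section by showing that Theorem~\ref{th:A} is sharp.

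\begin{proposition}\label{pr:sharp}
Let $\tau$ be a rational degree sequence with $\tau_0=0$ and all gaps at least $1$. There are a local ring $R$ and a minimal short complex over $R$ whose virtual degree sequence is $e(R)^{1/d}\tau$.
\end{proposition}

\begin{proof}
Choose an integer $s\ge1$ such that $s\tau$ is integral. Set $S=\bbQ[\![x_1,\dots,x_d]\!]$ and $R=\bbQ+(\bsx)^sS$. The extension $R\subseteq S$ is finite and is an isomorphism on punctured spectra, and $e(R)=s^d$. The matrices in a pure resolution of type $s\tau$ have entries in $(\bsx)^s$, so they define a minimal short complex $F$ over $R$. By \ref{ch:dutta}(1) and (3), $\chi_\infty(F)$ is the length of the module resolved. Hence the virtual degree sequence of $F$ is $s\tau$.
\end{proof}

\section{A Morse inequality}

We say that a complex $T$ is \emph{built from the layers} $T_1,\dots,T_r$ if there are morphisms $0=T^0\to T^1\to\dots\to T^r\simeq T$ in the derived category such that the cone of $T^{a-1}\to T^a$ is isomorphic to $T_a$. By the octahedral axiom, a layer may be replaced by layers from which it is built. Given a sequence $\bsy=y_1,\dots,y_d$, we call a list of layers \emph{$\bsy$-admissible} if each member is either
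\begin{enumerate}
\item[(a)] a complex of finite free modules in degrees $0,\dots,d$, or
\item[(b)] a shifted Koszul complex $\shift^mK(\bsy)$ with $m\ne0$.
\end{enumerate}
No condition is placed on the homology of the layers of type (a). The \emph{index} of the list is the sum of the signs $(-1)^m$ over the layers of type (b).

\begin{theorem}\label{th:morse}
Let $(S,\fm,k)$ be a complete local domain of dimension $d\ge1$, with $k$ algebraically closed of characteristic $p>0$, and let $\bsy$ be a system of parameters. If $T$ has finite length homology and is built from a $\bsy$-admissible list of layers of index $\iota$, then
\[
\chi_\infty(T)\ge\iota\cdot e(\bsy)\,.
\]
\end{theorem}

The proof closes this section. We first express $\chi_\infty$ in terms of a length function.

\begin{chunk}\label{ch:setup}
Choose a subring $A\subseteq S$ over which $S$ is finite, with $A=k[\![x_1,\dots,x_d]\!]$ in characteristic $p$, and $A=W(k)[\![x_2,\dots,x_d]\!]$ and $x_1=p$ in mixed characteristic. By \ref{ch:dutta}(3), in proving the theorem we may replace $S$ by a finite extension domain. So assume that $S$ is the integral closure of $A$ in a finite normal extension of its fraction field, with automorphism group $G$. Then $G$ acts transitively on each geometric fiber of $\spec S\to\spec A$; see \cite[Chapter V, \S2]{Bo}.

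Set $A_n=A[x_1^{1/p^n},\dots,x_d^{1/p^n}]$ and $\Lambda=\bigcup_nA_n$. Faltings' normalized length $\lambda$ is defined on $\bsx$-power torsion $\Lambda$-modules and takes values in $[0,\infty]$; see \cite{Fa} and \cite[\S2.2]{CLMST}. It is additive on short exact sequences, and it satisfies
\[
\lambda(\Lambda\otimes_{A_n}N)=p^{-nd}\,\ell_{A_n}(N)
\]
for $A_n$-modules $N$ of finite length. Its value on a module is the supremum of its values on finitely generated submodules. It follows that $\lambda(\varinjlim M_n)\le\liminf\lambda(M_n)$.
\end{chunk}

\begin{lemma}\label{le:B}
There is an $(S\otimes_A\Lambda)$-algebra $B$, with a $\Lambda$-linear action of $G$ extending the one on $S$, such that
\[
0<\lambda(B/\bsx B)<\infty\qquad\text{and}\qquad\lambda\HH_i(x_1^n,\dots,x_d^n;B)=0\quad\text{for all }i,n\ge1.
\]
\end{lemma}

\begin{proof}
In mixed characteristic, let $B$ be the perfectoidization \cite{BS} of $S\otimes_A\widehat\Lambda$, where $\widehat\Lambda$ is the $p$-adic completion. The group $G$ acts by functoriality. Cai, Lee, Ma, Schwede, and Tucker prove that for every system of parameters $\bsz$ of $S$ one has $\lambda\HH_i(\bsz;B)=0$ for $i\ge1$ and $\lambda(B/\bsz B)=e(\bsz;S)$; see \cite[Corollary 4.0.4, Propositions 4.0.10 and 4.0.14]{CLMST}.

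In characteristic $p$, let $B$ be the perfection of $S$. It is the colimit, over powers $q$ of $p$, of the rings $B_q=\Lambda\otimes_{A^{1/q}}S^{1/q}$. As $\Lambda$ is flat over $A^{1/q}$,
\[
\lambda\HH_i(x_1^n,\dots,x_d^n;B_q)=q^{-d}\,\ell\HH_i(x_1^{nq},\dots,x_d^{nq};S)\,.
\]
The right side tends to $0$ for $i\ge1$, and to $n^de(\bsx;S)$ for $i=0$; see \cite{Ro89}. This gives the vanishing and the finiteness. The regular ring $A^{1/q}$ is a direct summand of $S^{1/q}$. Therefore $\Lambda/\bsx\Lambda$ embeds in $B/\bsx B$, and $\lambda(B/\bsx B)\ge1$.
\end{proof}

\begin{chunk}\label{ch:B}
The local cohomology module $\HH^i_\fm(B)$ is a colimit of the Koszul homology modules $\HH_{d-i}(x_1^n,\dots,x_d^n;B)$. So it has normalized length zero for $i<d$. Consequently, a complex $Y$ of finite free $S$-modules in degrees $0,\dots,d$ satisfies
\begin{equation}\label{eq:typea}
\HH_n(Y\otimes B)=0\ \text{ for }n<0,\qquad\lambda\HH_n(\RG_\fm(Y\otimes B))=0\ \text{ for }n>0.
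\end{equation}
Here and below tensor products are over $S$.

Let $Z$ be a bounded complex of finite free $S$-modules with finite length homology. For large $n$ each $x_i^n$ acts null-homotopically on $Z$, so $Z$ is a direct summand of $Z\otimes K(x_1^n,\dots,x_d^n)$. By Lemma~\ref{le:B}, the homology of $Z\otimes B$ has finite normalized length. Thus
\[
\chi_\lambda(Z)=\sum_n(-1)^n\lambda\HH_n(Z\otimes B)
\]
defines a homomorphism $\knot S\to\bbR$. It is $G$-invariant, because $G$ acts $\Lambda$-linearly on $B$.
\end{chunk}

The next statement is a special case of the descent theorem in \cite[\S3]{OA2}.

\begin{proposition}\label{pr:descent}
Base change induces an isomorphism $\knot A_\bbQ\cong\knot S_\bbQ^G$.
\end{proposition}

\begin{proof}
For a quasi-projective $A$-scheme $Y$ with closed fiber $Y_0$, let $E_*(Y)$ be the nonconnective $K$-groups of $Y$ with supports in $Y_0$, tensored with $\bbQ$; see \cite{TT}.

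Let $K^{\inf}_\bbQ$ be the fiber of the Chern character from rationalized $K$-theory to the negative cyclic homology of $-\otimes\bbQ$. By Land and Tamme \cite[Corollary 3.9 and its proof, Theorem A.2]{LT}, it takes abstract blowup squares to cartesian squares. As $p$ vanishes on $Y_0$, the schemes $Y$ and $Y\setminus Y_0$ agree after tensoring with $\bbQ$. So $E(Y)$ is the fiber of $K^{\inf}_\bbQ(Y)\to K^{\inf}_\bbQ(Y\setminus Y_0)$. Hence $E_*$ has Mayer--Vietoris sequences for abstract blowup squares. In particular, it is insensitive to nilpotents.

Write $Y'=Y\times_A\spec S$, and call $Y$ \emph{good} if the pullback $\theta_Y\colon E_*(Y)\to E_*(Y')^G$ is bijective. Taking $G$-invariants is exact on $\bbQ$-vector spaces. So if three corners of an abstract blowup square are good, then so is the fourth. We prove that every $Y$ is good, by induction on $\dim Y$. By removing one irreducible component at a time, we may assume that $Y$ is integral.

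Suppose first that $Y'\to Y$ has a section, and let $\Omega$ be its orbit under $G$. Let $Z\subsetneq Y$ be the closed set where two distinct members of $\Omega$ agree. By transitivity, the finite map $\Omega\times Y\to Y'$ is surjective. Over $Y\setminus Z$ it is an isomorphism of the underlying reduced schemes. Taking invariants in the Mayer--Vietoris sequence gives an exact sequence
\[
\cdots\lra E_n(Y')^G\lra E_n(Y)\oplus E_n(Z')^G\lra E_n(Z)\lra\cdots.
\]
The map $E_n(Z')^G\to E_n(Z)$ is a left inverse of $\theta_Z$, so it is bijective by induction. Therefore $E_n(Y')^G\to E_n(Y)$ is bijective. It is a left inverse of $\theta_Y$, and so $Y$ is good.

In general, let $Y_1$ be a reduced irreducible component of $Y'$ that dominates $Y$. By \cite{RG} there is a birational blowup $\widetilde Y\to Y$ for which the strict transform $f\colon\widetilde Y_1\to\widetilde Y$ is finite and flat. The scheme $\widetilde Y_1$ is integral and maps to $\spec S$, so it is good by the previous paragraph. Both $f^*$ and $f_*$ commute with $\theta$, by flat base change. The composite $f_*f^*$ is multiplication by $[f_*\calo]$. This class is a unit of $\operatorname K_0(\widetilde Y)_\bbQ$, as classes of rank zero are nilpotent. Hence $\theta_{\widetilde Y}$ is a retract of $\theta_{\widetilde Y_1}$, and $\widetilde Y$ is good. The center and the exceptional locus of the blowup are good by induction. So $Y$ is good.

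The case $Y=\spec A$ is the desired statement.
\end{proof}

\begin{corollary}\label{co:compare}
There is a real number $\kappa>0$ such that $\chi_\lambda=\kappa\,\chi_\infty$ on $\knot S$.
\end{corollary}

\begin{proof}
Since $A$ is regular, $\knot A$ is generated by $K(\bsx)$. Thus for each $Z$ we have $\sum_{g\in G}[g^*Z]=c\,[K(\bsx)]$ in $\knot S_\bbQ$, for some $c\in\bbQ$. Apply the two $G$-invariant homomorphisms to get
\[
|G|\,\chi_\lambda(Z)=c\,\lambda(B/\bsx B)\qquad\text{and}\qquad|G|\,\chi_\infty(Z)=c\,e(\bsx;S)\,.
\]
So $\kappa=\lambda(B/\bsx B)/e(\bsx;S)$ works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:morse}]
Consider the perfect complexes $Y$ for which every module appearing in
\[
\chi^-(Y)=\sum_{n<0}(-1)^n\lambda\HH_n(Y\otimes B),\qquad
\chi^+(Y)=\sum_{n>0}(-1)^n\lambda\HH_n(\RG_\fm(Y\otimes B))
\]
is $\fm$-power torsion and of finite normalized length. This class is closed under extensions. For an exact triangle $Y'\to Y\to Y''\to$ in it, the long exact sequences in homology give
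\begin{align*}
\chi^-(Y)&=\chi^-(Y')+\chi^-(Y'')+\lambda\operatorname{Im}\bigl(\HH_0(Y''\otimes B)\to\HH_{-1}(Y'\otimes B)\bigr),\\
\chi^+(Y)&=\chi^+(Y')+\chi^+(Y'')+\lambda\operatorname{Im}\bigl(\HH_1\RG_\fm(Y''\otimes B)\to\HH_0\RG_\fm(Y'\otimes B)\bigr).
\end{align*}
Thus $\chi^-+\chi^+$ is superadditive. By \eqref{eq:typea} it vanishes on layers of type (a).

The homology of $K(\bsy)\otimes B$ is torsion, so $\RG_\fm$ does not change this complex. By \eqref{eq:typea} its homology has normalized length zero outside degree $0$. In degree $0$ it has normalized length $\kappa\,e(\bsy)$, by Corollary~\ref{co:compare}. So for $m\ne0$ the value of $\chi^-+\chi^+$ on $\shift^mK(\bsy)$ is $(-1)^m\kappa\,e(\bsy)$.

The homology of $T\otimes B$ is also torsion. Hence
\[
\kappa\,\chi_\infty(T)=\chi_\lambda(T)=\chi^-(T)+\lambda\HH_0(T\otimes B)+\chi^+(T)\ \ge\ \iota\,\kappa\,e(\bsy)\,.\qedhere
\]
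\end{proof}

\section{Complexes on the blowup}\label{se:blowup}

In this section $D$ is a local ring that need not be noetherian. We fix a sequence $\bsy=y_1,\dots,y_d$ in its maximal ideal with $\HH_i(\bsy;D)=0$ for $i\ge1$. Set $K=K(\bsy)$ and $c=d-1$. The goal is to construct the complexes to which Theorem~\ref{th:morse} will be applied.

\begin{proposition}\label{pr:T}
Let $F$ be a complex of finite free $D$-modules in degrees $0,\dots,d$ that is exact off $V(\bsy)$, with ranks $b_i$ satisfying $\sum_i(-1)^ib_i=0$. Let $t_0\le\dots\le t_d$ be integers and $1\le j\le d$ an index such that
\[
\partial_j(F_j)\subseteq(\bsy)^{t_j-t_{j-1}}F_{j-1}\,.
\]
Define $\Psi\colon\bbZ\to\bbZ$ by $\Psi(0)=0$ and $\Psi(u)-\Psi(u-1)=\prod_{l\ne j-1,j}(t_l-u)$.

Then there is a complex $T$, exact off $V(\bsy)$ and built from a $\bsy$-admissible list of layers of some index $\iota$, such that
\[
[T]-\iota\,[K]=c!\,[F]+\Bigl(\sum_{i=0}^d(-1)^ib_i\Psi(t_i)\Bigr)[K]
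\]
in the Grothendieck group of perfect $D$-complexes supported on $V(\bsy)$.
\end{proposition}

\begin{chunk}
Let $a_1\le\dots\le a_c$ be integers. Put $a_l=-\infty$ for $l\le0$ and $a_l=+\infty$ for $l>c$, and set
\[
g(u)=\prod_{l=1}^c(a_l-u),\qquad n(u)=\#\{1\le l\le c\mid a_l<u\}\,.
\]
Thus $g(u)=(-1)^{n(u)}|g(u)|$. Multiplication of binary linear forms is a finite flat map $\rho\colon(\bbP^1_\bbZ)^c\to\bbP^c_\bbZ$ of degree $c!$, with $\rho^*\calo(1)=\calo(1,\dots,1)$. Following \cite[Theorem 6.1]{ES}, consider the vector bundle
\[
V=\rho_*\calo(a_1-1,\dots,a_c-1)
\]
of rank $c!$. Let $W_u$ be the \v Cech complex of $V(-u)$ for the standard cover. The projection formula and the K\"unneth formula give
\begin{equation}\label{eq:W}
W_u\simeq\shift^{-n(u)}\bbZ^{|g(u)|}.
\end{equation}
\end{chunk}

\begin{chunk}
Let $P=\bbZ[Y_1,\dots,Y_d]$, and let $X_0$ be the blowup of $\spec P$ along $(\bsY)$. This is the relative spectrum of $\bigoplus_{n\ge0}\calo(n)$ over $\bbP^c_\bbZ$, and $\calo(1)$ pulls back to the ideal of the exceptional divisor. We write $V$ also for its pullbacks. Then $\RG(X_0,V(-t))$ is represented by
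\[
C^0_t=\bigoplus_{u\le t}W_u\,,
\]
where each $Y_i$ maps $W_u$ to $W_{u-1}$. As $X_0$ is proper and birational over the regular ring $P$, this complex is perfect, of rank $c!$.

Map $P$ to $D$ by $Y_i\mapsto y_i$. The hypothesis on $\bsy$ says that $\tor^P_i(P/(\bsY),D)=0$ for $i\ge1$. The same then holds for the modules $P/(\bsY)^n$ and $(\bsY)^n$, and one has $(\bsY)^n\otimes_PD=(\bsy)^n$. So $X=X_0\times_P\spec D$ is the blowup of $\spec D$ along $(\bsy)$, and this base change is Tor-independent. Hence
\[
C_t:=\RG(X,V(-t))\simeq C^0_t\otimes^{\mathrm L}_PD
\]
is a perfect $D$-complex of rank $c!$. The quotient $C^0_u/C^0_{u-1}$ is $W_u$, with $\bsY$ acting as zero. By \eqref{eq:W}, the inclusion $V(-u+1)\subseteq V(-u)$ therefore induces an exact triangle
\begin{equation}\label{eq:triangle}
C_{u-1}\lra C_u\lra\shift^{-n(u)}K^{|g(u)|}\lra\,.
\end{equation}
\end{chunk}

\begin{lemma}\label{le:amplitude}
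If $0\le i\le d$ and $a_{i-1}\le t\le a_{i+1}$, then $\shift^iC_t$ is quasi-isomorphic to a complex of finite free modules in degrees $0,\dots,d$.
\end{lemma}

\begin{proof}
Let $k$ be the residue field of $D$. Since $C_t$ is perfect and $D$ is local, it suffices to show that the homology of
\[
C_t\otimes^{\mathrm L}_Dk\simeq K(\bsY)\otimes_PC^0_t\otimes_\bbZ k
\]
lies in degrees $-i,\dots,d-i$. Filter by Koszul degree. The graded pieces are sums of complexes $\shift^eW_u\otimes k$ with $0\le e\le d$ and $u\le t$. For such $u$ one has $n(u)\le i$, since $u\le a_{i+1}$. So there is no homology below degree $-i$.

For the other bound, set $C^0_\infty=\bigoplus_{u\in\bbZ}W_u$. Each term of this complex is a sum of modules on each of which some $Y_l$ acts invertibly. So $K(\bsY)\otimes_PC^0_\infty$ is acyclic, and
\[
C_t\otimes^{\mathrm L}_Dk\simeq\shift^{-1}K(\bsY)\otimes_P(C^0_\infty/C^0_t)\otimes_\bbZ k\,.
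\]
Now the graded pieces are sums of complexes $\shift^{e-1}W_u\otimes k$ with $u>t\ge a_{i-1}$. For such $u$ one has $n(u)\ge i-1$. So there is no homology above degree $(d-1)-(i-1)=d-i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:T}]
Take for $a_1,\dots,a_c$ the integers $t_l$ with $l\ne j-1,j$. Then $g(u)=\Psi(u)-\Psi(u-1)$. One has $a_{i-1}\le t_i\le a_{i+1}$ for all $i$, and
\begin{equation}\label{eq:ends}
t_i=a_{i+1}\ \text{ for }i\le j-2,\qquad t_i=a_{i-1}\ \text{ for }i\ge j+1.
\end{equation}
Set $w_i=t_{j-1}$ for $i<j$, and $w_i=t_j$ for $i\ge j$. On $X$ the sheaf $\calo(1)$ is the invertible ideal $\bsy\calo_X$. The hypothesis on $\partial_j$ means that the differential of $F$ makes the sheaves
\[
\widetilde F_i=F_i\otimes_DV(-w_i)
\]
into a complex $\widetilde F$, which contains $F\otimes_DV(-t_{j-1})$ as a subcomplex. Set $T=\RG(X,\widetilde F)$.

\emph{The class of $T$.} The derived global sections of the subcomplex are $F\otimes_DC_{t_{j-1}}$. This has class $c!\,[F]$, because $C_{t_{j-1}}$ is represented by a finite free complex of rank $c!$. By \eqref{eq:triangle}, the derived global sections of the quotient are built from shifts of $K$, and the $i$th term contributes $(-1)^ib_i(\Psi(w_i)-\Psi(t_{j-1}))[K]$. So $T$ is exact off $V(\bsy)$. Since $\sum_i(-1)^ib_i=0$, we obtain
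\begin{equation}\label{eq:classT}
[T]=c!\,[F]+\Bigl(\sum_i(-1)^ib_i\Psi(w_i)\Bigr)[K]\,.
\end{equation}

\emph{The layers of $T$.} The brutal truncations of $\widetilde F$ show that $T$ is built from $b_i$ copies of $\shift^iC_{w_i}$, for $0\le i\le d$. Each $\shift^iC_{t_i}$ is of type (a), by Lemma~\ref{le:amplitude}. We compare the two complexes.
\begin{itemize}
\item If $i=j-1$ or $i=j$, they are equal.
\item If $i\le j-2$, then $t_i\le w_i$. By \eqref{eq:triangle}, $\shift^iC_{w_i}$ is built from $\shift^iC_{t_i}$ and $|g(u)|$ copies of $\shift^{i-n(u)}K$ for each $t_i<u\le w_i$. By \eqref{eq:ends} one has $n(u)\ge i+1$, so these shifts are negative.
\item If $i\ge j+1$, then $w_i\le t_i$. Rotating \eqref{eq:triangle} shows that $\shift^iC_{w_i}$ is built from $\shift^iC_{t_i}$ and $|g(u)|$ copies of $\shift^{i-n(u)-1}K$ for each $w_i<u\le t_i$. By \eqref{eq:ends} one has $n(u)\le i-2$, so these shifts are positive.
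\end{itemize}
The resulting list is therefore $\bsy$-admissible. In each case the signs of the Koszul layers of $\shift^iC_{w_i}$ add up to $(-1)^i(\Psi(w_i)-\Psi(t_i))$. Hence
\[
\iota=\sum_i(-1)^ib_i\bigl(\Psi(w_i)-\Psi(t_i)\bigr).
\]
Subtracting $\iota[K]$ from \eqref{eq:classT} finishes the proof.
\end{proof}

\section{Passage to arbitrary local rings}\label{se:proof}

We now prove Theorem~\ref{th:key}. The proof uses the absolute integral closure in positive residue characteristic, and ultraproducts in residue characteristic zero.

\begin{chunk}\label{ch:plus}
Let $R$ be a complete local domain of residue characteristic $p>0$, with absolute integral closure $R^+$. Let $\bsy$ be a system of parameters of a finite extension of $R$ inside $R^+$. We need two facts.
\begin{enumerate}
\item $\HH_i(\bsy;R^+)=0$ for $i\ge1$.

In characteristic $p$ this is due to Hochster and Huneke \cite{HH92}. In mixed characteristic, Bhatt \cite[Corollary 5.17]{Bh} proves that $\bsy$ is regular on the $p$-adic completion of $R^+$. Completion does not change the Koszul homology: $p$ acts invertibly on the cone of the completion map, while a power of $p$ is null-homotopic on $K(\bsy)$.
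\item For $N\ge d$, the integral closure of $(\bsy)^NR^+$ is contained in $(\bsy)^{N-d+1}R^+$.

This is the Brian\c con--Skoda theorem for $R^+$. See \cite[Theorem 7.1]{HH95} in characteristic $p$, and \cite[Theorem 2.13]{He} or \cite[Corollary 5.1]{RS} in mixed characteristic.
\end{enumerate}
\end{chunk}

\begin{proof}[Proof of Theorem~\ref{th:key}]
The complex $F$ is exact at a nonmaximal prime, so $\sum_i(-1)^ib_i=0$. Normalize $\sigma$ so that $\sigma_{j-1}=0$ and $\sigma_j=1$. By \ref{ch:dutta} we may assume that $R$ is complete with $k$ algebraically closed. By \ref{ch:dutta}(2) and its counterpart for $e(I)$, we may also assume that $R$ is a domain. Choose a system of parameters $\bsf=f_1,\dots,f_d$ that generates a reduction of $I$. Then $e(\bsf)=e(I)$, and the entries of $\partial_j$ are integral over $(\bsf)$.

\medskip
\emph{Suppose $k$ has characteristic $p>0$.} Fix $N\ge d$ and choose $y_i\in R^+$ with $y_i^N=f_i$. Set
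\[
s=N-d+1\qquad\text{and}\qquad t_l=\lfloor s\sigma_l\rfloor\,,
\]
so that $t_j-t_{j-1}=s$. The entries of $\partial_j$ are integral over $(\bsy)^N$. By \ref{ch:plus}(2) they lie in $(\bsy)^sR^+$. In view of \ref{ch:plus}(1), Proposition~\ref{pr:T} applies to $F\otimes_RR^+$ over the local ring $D=R^+$. Write $\Psi_N$ for the function defined there.

The ring $R^+$ is the filtered union of the finite extension domains $S$ of $R[\bsy]$ that it contains. The conclusion of Proposition~\ref{pr:T} is witnessed by finitely many matrices and identities among them. These describe finite free complexes, chain maps, and homotopies, including the null-homotopies of powers of the $y_i$ that express the support conditions. So the conclusion already holds over one such $S$. This ring is a complete local domain with residue field $k$. Theorem~\ref{th:morse} now gives
\[
(d-1)!\,\chi_\infty(F\otimes_RS)+e(\bsy;S)\sum_i(-1)^ib_i\Psi_N(t_i)\ \ge\ 0\,.
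\]
With $r=\rank_RS$ one has $\chi_\infty(F\otimes_RS)=r\chi_\infty(F)$ and $e(\bsy;S)=r\,e(I)/N^d$. Therefore
\[
\chi_\infty(F)\ \ge\ -\frac{e(I)}{(d-1)!}\sum_i(-1)^ib_i\,\frac{\Psi_N(t_i)}{N^d}\,.
\]
The ring $S$ no longer appears. As $N\to\infty$ we have $t_l/N\to\sigma_l$, and the Riemann sums $\Psi_N(t_i)/N^d$ converge to
\[
\int_0^{\sigma_i}\prod_{l\ne j-1,j}(\sigma_l-u)\,du=-(d-1)!\,\Phi(\sigma_i)\,.
\]
Hence $\chi_\infty(F)\ge e(I)L_{\sigma,j}(b)$. Together with the initial reductions, this proves the theorem for all local rings of positive residue characteristic.

\medskip
\emph{Suppose $k$ has characteristic zero.} Then $R$ is finite over $A=k[\![X_1,\dots,X_d]\!]$, via $X_i\mapsto f_i$. Aschenbrenner and Schoutens \cite{AS} construct fields $k_w$ of positive characteristic, an ultrafilter on the set of indices $w$, and a faithfully flat map
\[
A\lra A_\natural,\qquad X_i\mapsto X_i,
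\]
where $A_\natural$ is the ultraproduct of the rings $A_w=k_w[\![X_1,\dots,X_d]\!]$. Note that $A_\natural/(X_1,\dots,X_d)$ is a field, so this base change preserves finite lengths.

The $A$-algebra $R$ is described by a finite presentation matrix and a multiplication table. Choosing representatives for their entries exhibits $R\otimes_AA_\natural$ as an ultraproduct of finite $A_w$-algebras $R_w$. Choosing representatives for matrix entries likewise turns a bounded complex $Z$ of finite free $R$-modules into complexes $Z_w$ over $R_w$. All assertions about these objects are meant for almost all $w$, and follow from \L o\'s's theorem.

The relations $\fm^n\subseteq(\bsf)$ and $R/\fm=k$ transfer, so $R_w$ is local with residue field $k_w$. By flatness, the ultraproduct of the modules $\HH_i(Z_w)$ is $\HH_i(Z)\otimes_AA_\natural$. So if $Z$ has finite length homology, then
\begin{equation}\label{eq:transfer}
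\ell\HH_i(Z_w)=\ell\HH_i(Z)\qquad\text{for all }i.
\end{equation}
Apply this to $K(\bsf)$. The Koszul complex on $\bsf_w$ then has Euler characteristic $e(I)>0$. Thus $\dim R_w=d$ and $e(\bsf_w)=e(I)$.

The class $\psi^t[F]$ is a universal integer combination of classes of complexes formed from $F$ by tensor products and Dold--Puppe exterior powers \cite{GS}. The matrix entries of these complexes are universal polynomials in those of $F$. Hence \eqref{eq:transfer} gives $\chi(\psi^tF_w)=\chi(\psi^tF)$ for $1\le t\le d+1$. By \ref{ch:dutta}(4) we get $\chi_\infty(F_w)=\chi_\infty(F)$.

Finally, equations of integral dependence transfer. So the ideal $I_w$ generated by $\bsf_w$ and the entries of the $j$th differential of $F_w$ is integral over $(\bsf_w)$, and $e(I_w)=e(I)$. The case already proved, applied to $R_w$, $F_w$, and $I_w$, is the desired inequality.
\end{proof}

\section{Flat local maps}

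This section contains the proof of Theorem~\ref{th:C}. It starts from the complex used in \cite[Proposition 8.3]{IMW}. We cut the ambient ring down to dimension $h$, so that only the Betti numbers of the closed fiber remain.

\begin{proof}[Proof of Theorem~\ref{th:C}]
Let $\sigma$ be the virtual degree sequence of the minimal $Q$-free resolution of $\overline S$. Then
\[
h!\,\ell(\overline S)=\beta_i^Q(\overline S)\prod_{l\ne i}|\sigma_l-\sigma_i|\ \ge\ \beta^Q_i(\overline S)\,i!\,(h-i)!\,\delta^h,
\]
which is the second inequality. The final assertions follow from the cases $i=h$ and $i=1$. It remains to prove the first inequality.

The numbers $\beta^Q_i(\overline S)$ are the ranks of the Koszul homology of $\overline S$ on minimal generators of its maximal ideal. So they, and hence $\sigma$, do not depend on the presentation and are unchanged by extension of the residue field. We may thus assume that $R$ and $S$ are complete and that the residue field of $S$ is algebraically closed.

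Set $n=\dim R=\dim S$. A prime filtration of $R$ and flatness give
\[
e(S)=\sum_{\dim R/\fp=n}\ell(R_\fp)\,e(S/\fp S)\,.
\]
Each map $R/\fp\to S/\fp S$ is flat with closed fiber $\overline S$. So we may assume that $R$ is a domain.

Choose a minimal Cohen factorization $R\to T\twoheadrightarrow S$; see \cite{AFH}. Thus $T$ is complete and flat over $R$, its closed fiber is regular of dimension $h$, and $e(T)=e(R)$. We take $Q$ to be this fiber. Let $P$ be the minimal $T$-free resolution of $S$. As $T$ and $S$ are flat over $R$, the complex $P\otimes_TQ$ is the minimal resolution of $\overline S$. So $P$ has length $h$ and Betti numbers $\beta^Q_i(\overline S)$.

Choose $\bsz=z_1,\dots,z_n$ in the maximal ideal of $T$ successively and in general position. Then $\bsz$ generates a reduction of the maximal ideal of $S$, and each $z_{i+1}$ avoids the nonmaximal associated primes of $T/(z_1,\dots,z_i)$. The ring $T'=T/(\bsz)$ has dimension $h$, and $\HH_i(\bsz;T)$ has finite length for $i\ge1$. If $\bsz'$ lifts a minimal reduction of the maximal ideal of $T'$, then
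\[
e(T')=\chi(K(\bsz')\otimes_TT')=\chi(K(\bsz,\bsz'))\ \ge\ e(T)=e(R)\,.
\]

The proof of \cite[Proposition 8.3]{IMW} shows that in this situation
\[
\chi_\infty(K(\bsz)\otimes_TP)=e(S)\,.
\]
Localized Chern characters are multiplicative, and that of $K(\bsz)$ is intersection with the divisors of $z_1,\dots,z_n$; see \cite[\S18.1]{Fu}. By the choice of $\bsz$, this intersection takes the top-dimensional fundamental cycle of $T$ to that of $T'$. Hence the minimal short complex $P'=P\otimes_TT'$ over $T'$ satisfies $\chi_\infty(P')=e(S)$.

The Betti numbers of $P'$ are $\ell(\overline S)\,\pi_i(\sigma)$. By the uniqueness in Theorem~\ref{th:A}, its virtual degree sequence is $\gamma\sigma$, where $\gamma^h=e(S)/\ell(\overline S)$. The same theorem gives $(\gamma\delta)^h\ge e(T')\ge e(R)$, which is the first inequality.
\end{proof}

\begin{example}
Suppose $h\ge2$ and $\overline S=Q/\mathfrak q^r$, where $\mathfrak q$ is the maximal ideal of $Q$ and $r\ge2$. The virtual degree sequence is $(0,r,r+1,\dots,r+h-1)$, so $\delta=1$. The upper bound $e(S)\le\ell(\overline S)\,e(R)$ always holds, since the right side is the multiplicity of $\fm S$. Theorem~\ref{th:C} therefore determines the multiplicity of $S$:
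\[
e(S)=\binom{r+h-1}h\,e(R)\,.
\]
\end{example}

\end{document}
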